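\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title{Spiral Domains and the Biholomorphic Type of Attracting Fatou Components in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known attracting Fatou components of automorphisms of $\C^2$ are biholomorphic to $\C^2$ or to $\C\times\C^*$, and it has been asked whether other biholomorphic types, or other homotopy types, exist. We show that they do. For an explicit family of leading terms at a parabolic fixed point, every automorphism with such a leading term has an invariant attracting Fatou component biholomorphic to $\C\times R$, where $R$ is read off from the leading term. In dimension two, $R$ can be the disc, any annulus, or the Milnor fibre of a weighted homogeneous polynomial. In particular, the Kobayashi pseudodistance of an attracting component need not vanish, and every free group of finite rank occurs as a fundamental group. We also obtain the components $\C^2\times R$ for polynomial automorphisms of $\C^3$.
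\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a holomorphic automorphism of $\C^d$, $d\geq2$. The Fatou set of $F$ is the largest open set on which the iterates $(F^n)_{n\geq0}$ form a normal family, and its connected components are the Fatou components. A basic problem is to decide which complex manifolds arise in this way. The first case to consider is that of an \emph{attracting} component, meaning that $F(\Omega)=\Omega$ and that all orbits in $\Omega$ converge to one fixed point $p\in\overline\Omega$. If $p\in\Omega$, then $\Omega$ is biholomorphic to $\C^d$, see \cite{RR,PVW}.

Less is known when $p\in\partial\Omega$, in which case $\Omega$ is called \emph{non-recurrent}. For polynomial automorphisms of $\C^2$ the component is again a copy of $\C^2$, by results of Ueda \cite{Ueda} and Lyubich--Peters \cite{LP}; see the introduction of \cite{BRS}. The basins of automorphisms of $\C^2$ tangent to the identity that were constructed by Weickert \cite{Wei} and Vivas \cite{Viv} are also copies of $\C^2$. Stens\o nes and Vivas \cite{SV} found a basin $\C^2\times\C^*$ in $\C^3$. Bracci, Raissy and Stens\o nes \cite{BRS} then constructed attracting Fatou components biholomorphic to $\C\times(\C^*)^{d-1}$ for every $d\geq2$, and Reppekus \cite{Rep1} obtained periodic cycles of such components.

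All of these examples have the form $\C^{d-m}\times(\C^*)^m$. They have the homotopy type of a torus, and their Kobayashi pseudodistance vanishes identically. The question whether there are other non-recurrent attracting components, even up to homotopy, is raised in \cite{Rep1}; the last chapter of \cite{Rep2} surveys this classification problem. To our knowledge, no component other than $\C^2$ and $\C\times\C^*$ has been found in dimension two.

\medskip

Our starting point is the recent work of Boc Thaler \cite{BT} on germs with 2-jet
\begin{equation}\label{2jet}
(z,w)\mapsto(z-z^2,\,w+w^2+bz^2),\qquad b>\tfrac14,
\end{equation}
which extends his work with Astorg on skew products \cite{ABT}. These germs have \emph{spiral domains}, a phenomenon found earlier by Rivi \cite{Rivi} and studied by Rong \cite{Rong}. In a spiral domain of \eqref{2jet} the direction of the $n$-th iterate rotates by an angle proportional to $\log n$, and the rotation can be undone by a time-dependent change of coordinates with summable errors. The Lavaurs-type theorem of \cite{BT} describes different orbits, which pass through the eggbeater and come out at a definite distance from the origin.

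We use the first mechanism to construct a holomorphic first integral on a basin, and the second as a guide to where the basin ends. The range of the first integral turns out to be a proper subdomain of the space of directions. This is the source of the new Fatou components.

\subsection{Statement of results}

We begin with the simplest case. Automorphisms with 2-jet \eqref{2jet} exist by Theorem \ref{th:jet} below.

\begin{thm}\label{th:disc}
Every automorphism of $\C^2$ whose 2-jet at the origin is \eqref{2jet} has two invariant non-recurrent attracting Fatou components biholomorphic to $\C\times\D$.
\end{thm}

This is an instance of a statement valid in every dimension.

\medskip

{\bf Notation:} {\it Fix positive integers $a_1,\dots,a_d$ and let $\pi_j$ be the coordinate functions of $\C^d$. For $\lambda\in\C^*$ and $x\in\C^d$ set
$$
\lambda\cdot x:=(\lambda^{a_1}\pi_1x,\dots,\lambda^{a_d}\pi_dx),\qquad |x|_a:=\max_j|\pi_jx|^{1/a_j},\qquad E:=\diag(a_1,\dots,a_d).
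$$
We write $O_x(\epsilon)$ for a vector whose $j$-th coordinate is $O(\epsilon|x|_a^{a_j})$ for every $j$. The Euclidean norm is $\|\cdot\|$.}

\medskip

Let $h$ be a non-constant polynomial with $h(\lambda\cdot x)=\lambda^\nu h(x)$, and put $\gamma:=1/\nu$. Let $A$ be a diagonal matrix with entries in $i\R$; we allow $A=0$. Define
\begin{equation}\label{eq:X}
X(x):=h(x)Ax-k(x)Ex,\qquad k(x):=\gamma\big(h(x)+dh_x(Ax)\big).
\end{equation}
We consider automorphisms $F$ of $\C^d$ such that
\begin{equation}\label{map1}
F(x)=x+X(x)+O_x(|x|_a^{\nu+1})\qquad\text{as }x\to0.
\end{equation}
When all weights are equal to $1$, this says that the first nonlinear term of $F$ is $X$.

Let $\T$ be the closure of $\{e^{sA}:s\in\R\}$, which is a compact torus. Set
$$
M:=\{h=1\},\qquad \ccal:=\{x\in\C^d:\ h(gx)\neq0\text{ for all }g\in\T\}.
$$
By Euler's identity $dh_x(Ex)=\nu h(x)$, the hypersurface $M$ is smooth. The set $\ccal$ is open, and it is invariant under $\T$ and under the dilations $x\mapsto\lambda\cdot x$.

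\begin{defi}\label{def:basin}
Let $R$ be a connected component of $M\cap\ccal$. The basin $\Omega_R$ is the set of points $x$ whose orbit $x_n:=F^n(x)$ has the following two properties:
\begin{enumerate}
\item $nh(x_n)\to1$;
\item for large $n$, the points $y_n:=h(x_n)^{-\gamma}\cdot x_n\in M$ remain in a compact subset of $R$.
\end{enumerate}
Here and below, powers and logarithms are taken with the principal branch, unless stated otherwise.
\end{defi}

Our main result identifies these basins.

\begin{thm}\label{th:main}
Let $F$ be an automorphism of $\C^d$ of the form \eqref{map1}, and let $R$ be a connected component of $M\cap\ccal$. Then $\Omega_R$ is an invariant non-recurrent Fatou component of $F$, attracted to the origin. There is a biholomorphism
$$
(\tau,\sigma):\Omega_R\to\C\times R\qquad\text{with}\qquad \tau\circ F=\tau+1,\quad\sigma\circ F=\sigma.
$$
\end{thm}

No arithmetic condition is imposed, and the terms of higher order are arbitrary. By choosing $h$ and $A$ we answer the question above in dimension two.

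\begin{coro}\label{cor:two}
Let $R$ be one of the following Riemann surfaces:
\begin{enumerate}
\item the unit disc;
\item an annulus $\{r<|u|<1\}$ with $0\leq r<1$;
\item a connected curve $\{h=1\}\subset\C^2$, where $h$ is weighted homogeneous.
\end{enumerate}
Then some automorphism of $\C^2$ tangent to the identity has an invariant non-recurrent attracting Fatou component biholomorphic to $\C\times R$.

Consequently, such components have uncountably many biholomorphic types, they realize the homotopy type of every finite connected graph, and they can carry non-constant bounded holomorphic functions.
\end{coro}

In any dimension, the Kobayashi pseudometric can be non-degenerate in all directions but one.

\begin{coro}\label{cor:ball}
For every $d\geq2$, the product of $\C$ with the unit ball of $\C^{d-1}$ is biholomorphic to an invariant attracting Fatou component of an automorphism of $\C^d$.
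\end{coro}

In the last section we show that the classification for polynomial automorphisms of $\C^2$ does not survive in dimension three.

\begin{thm}\label{th:poly}
For every $R$ as in Corollary \ref{cor:two}, some polynomial automorphism of $\C^3$ has an invariant non-recurrent attracting Fatou component biholomorphic to $\C^2\times R$.
\end{thm}

Several ingredients of the proof come from earlier work. The removal of the rotation in Section \ref{sec:spiral} follows \cite[Section 2]{BT}. The use of a function $h$ that evolves almost autonomously is familiar from the one-resonant germs of \cite{BZ}. For $A=0$ and equal weights the fixed point is dicritical, and local basins of dicritical germs of $\C^2$ appear in \cite{Bro}. As in \cite{BRS}, we identify the global basin by exhibiting it as a fibre bundle. Runge embeddings of $\C\times R$ in $\C^2$, for smooth algebraic curves $R\subset\C^2$, were obtained by non-dynamical methods in \cite{FW}.

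The main difficulty is to show that the basin is a whole Fatou component. In \cite{BRS} this is done with two invariant Siegel discs, which require a Brjuno condition and are not available here. We use instead a plurisubharmonic function measuring the rate of convergence, a device employed for Baker domains in \cite{ABFP}, and combine it with the theorems of Montel and Hurwitz.

\section{Spiral domains}\label{sec:spiral}

The maps we need are supplied by the following theorem of Weickert \cite{Wei} and Forstneri\v c \cite{For}. For the polynomial case see also \cite{Anick}.

\begin{thm}\label{th:jet}
Let $P$ be a germ of biholomorphism of $(\C^d,0)$, $d\geq2$, and let $N\geq2$. There is an automorphism $F$ of $\C^d$ with $F(x)=P(x)+O(\|x\|^N)$. If $\det dP\equiv1$, then $F$ can be chosen to be a polynomial automorphism.
\end{thm}

Taking $P=\mathrm{Id}+X$ and $N=\max_j a_j+\nu+1$ gives automorphisms of the form \eqref{map1} that are tangent to the identity. Until the end of Section \ref{sec:proof}, we fix any $F$ of the form \eqref{map1} and a component $R$ of $M\cap\ccal$.

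By Euler's identity,
\begin{equation}\label{eq:dhX}
dh_x(X(x))=-h(x)^2.
\end{equation}
Hence the vector field $Y(y):=X(y)+\gamma Ey=Ay-\gamma\,dh_y(Ay)Ey$ is tangent to $M$. Its flow on $M$ is
\begin{equation}\label{eq:flow}
\varphi_s(y)=h(e^{sA}y)^{-\gamma}\cdot e^{sA}y,
\end{equation}
where the root is continued in $s$ from the value $1$ at $s=0$. The flow is defined as long as $h(e^{sA}y)\neq0$. In particular, $(\varphi_s)_{s\in\R}$ is a group of automorphisms of $R$.

\begin{lem}\label{lem:flow}
The manifold $R$ is Stein. For every compact $K\subset R$ there are $\theta>0$ and a compact $K'\subset R$ such that the maps $\varphi_s$ with $|\im s|\leq\theta$ are defined on $K$, send $K$ into $K'$, and are uniformly Lipschitz on $K$.
\end{lem}

\begin{proof}
The sets
$$
R_c:=\{y\in R:\ \|y\|\leq 1/c,\ |h(gy)|\geq c\text{ for all }g\in\T\},\qquad c>0,
$$
are compact and exhaust $R$. They are holomorphically convex, because the functions $1/h(gy)$ are holomorphic on $R$. So $R$ is Stein.

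Let $K_1\subset R$ be a compact neighborhood of $K$. The set $\T K_1$ is compact in $\ccal$, so by \eqref{eq:flow} the union of the sets $\varphi_s(K_1)$, $s\in\R$, is relatively compact in $R$. On its closure the flow is defined for small imaginary times. Writing $\varphi_s=\varphi_{i\,\im s}\circ\varphi_{\re s}$ gives $\theta$ and $K'$. The Lipschitz bound follows from Cauchy's estimates on $K_1$.
\end{proof}

\begin{lem}\label{lem:exp}
As $x\to0$ we have
\begin{align}
h(F(x))&=h(x)-h(x)^2+O(|x|_a^{2\nu+1}),\label{eq:h}\\
F(x)&=e^{-k(x)}\cdot\big(e^{h(x)A}x\big)+O_x(|x|_a^{\nu+1}).\label{eq:lin}
\end{align}
If $x=t^{-\gamma}\cdot y$, where $y$ lies in a compact subset of $M$, $|\arg t|\leq\pi/4$ and $|t|$ is large, then $F(x)=t_1^{-\gamma}\cdot y_1$ with $y_1\in M$ and
\begin{equation}\label{eq:ty}
t_1=t+1+O(|t|^{-\gamma}),\qquad y_1=y+\frac{Y(y)}{t}+O(|t|^{-1-\gamma}).
\end{equation}
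\end{lem}

\begin{proof}
For $y$ bounded and $\lambda\to0$, condition \eqref{map1} reads
$$
\lambda^{-1}\cdot F(\lambda\cdot y)=y+\lambda^\nu X(y)+O(|\lambda|^{\nu+1}).
$$
Take $\lambda=|x|_a$. Since $2\nu\geq\nu+1$, Taylor's formula together with \eqref{eq:dhX} and \eqref{eq:X} gives \eqref{eq:h} and \eqref{eq:lin}.

Now take $\lambda=t^{-\gamma}$ and $t_1:=1/h(F(x))$. Applying $h$ gives $t/t_1=1-1/t+O(|t|^{-1-\gamma})$, which is the first part of \eqref{eq:ty}. The second follows from
$$
y_1=(t_1/t)^\gamma\cdot\big(y+X(y)/t+O(|t|^{-1-\gamma})\big).\qedhere
$$
\end{proof}

Thus $t$ grows like $n$, while $y$ follows the flow $\varphi$ for a time close to $\log n$. We remove this motion by setting
$$
\Psi(t,\eta):=t^{-\gamma}\cdot\varphi_{\log t}(\eta),\qquad S(\theta,r):=\{t\in\C:\ |\arg(t-r)|<\theta\}.
$$

\begin{prop}\label{prop:trap}
Let $U\Subset R$ be open. There are $\theta\in(0,\pi/4)$ and $C>0$ such that the following holds for all large $r$, with $S:=S(\theta,r)$. The map $\Psi$ is a biholomorphism from $S\times U$ onto an open subset of $\Omega_R$. The orbit of $\Psi(t,\eta)$ has the form $\Psi(t_n,\eta_n)$ with $t_n\in S$ and
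\begin{equation}\label{eq:teta}
|t_{n+1}-t_n-1|\leq C|t_n|^{-\gamma},\qquad\|\eta_{n+1}-\eta_n\|\leq C|t_n|^{-1-\gamma}.
\end{equation}
The sequence $\eta_n$ converges uniformly on $S\times U$ to a limit $\sigma\in R$, and $\|\sigma-\eta_n\|\leq C|t_n|^{-\gamma}$.
\end{prop}

\begin{proof}
Let $K\subset R$ be a compact neighborhood of $\overline U$, and let $K'$ be given by Lemma \ref{lem:flow}. Choose $\theta<\pi/4$ so that the lemma applies both to $K$ and to a compact neighborhood of $K'$. Then $\Psi$ is defined on $S\times K$. It is injective there, since $t=1/h(\Psi(t,\eta))$ and $\varphi_{\log t}$ is injective.

Let $(t,\eta)\in S\times K$ and $y=\varphi_{\log t}(\eta)\in K'$. By \eqref{eq:ty} we have $t_1\in S$ when $r$ is large, and $\log t_1-\log t=1/t+O(|t|^{-1-\gamma})$. Hence
$$
y_1=\varphi_{\log t_1}(\eta)+O(|t|^{-1-\gamma}).
$$
Applying the uniformly Lipschitz map $\varphi_{-\log t_1}$ gives \eqref{eq:teta} for one step.

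As long as $\eta_n\in K$, we have $\re t_{n+1}\geq\re t_n+\frac12$. Therefore the sum of the increments $\|\eta_{j+1}-\eta_j\|$ over $j\geq n$ is $O(|t_n|^{-\gamma})$. This is $O(r^{-\gamma})$, so for large $r$ a sequence starting in $U$ never leaves $K$, and it converges as stated. Finally, $t_n/n\to1$ and $y_n\in K'$, so $\Psi(t,\eta)\in\Omega_R$.
\end{proof}

Conversely, let $x\in\Omega_R$ and $t_n:=1/h(x_n)$. Then $t_n/n\to1$, and by Lemma \ref{lem:flow} the points $\eta_n:=\varphi_{-\log t_n}(y_n)$ eventually lie in some open $U\Subset R$. So the orbit of $x$ enters the corresponding set $\Psi(S\times U)$. This proves the following.

\begin{coro}\label{cor:open}
The set $\Omega_R$ is open and non-empty, and $F(\Omega_R)=\Omega_R$. The iterates converge to $0\notin\Omega_R$ locally uniformly on $\Omega_R$, and each orbit satisfies $|x_n|_a\asymp n^{-\gamma}$. The map $\sigma:=\lim\eta_n:\Omega_R\to R$ is holomorphic, and $\sigma\circ F=\sigma$.
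\end{coro}

\section{Fatou coordinates}\label{sec:fatou}

In this section we show that $\sigma$ is a trivial fibration. The errors in the first estimate of \eqref{eq:teta} are not summable, so we construct the Fatou coordinate from differences of orbits in the same fibre.

\begin{lem}\label{lem:local}
Let $U\Subset U'\Subset U''\Subset R$ be concentric balls in a chart of $R$. There is a holomorphic function $\tau_U$ on $\sigma^{-1}(U)$ such that $\tau_U\circ F=\tau_U+1$ and $(\tau_U,\sigma):\sigma^{-1}(U)\to\C\times U$ is a biholomorphism. If $\sigma(x)=\sigma(x')\in U$, then
\begin{equation}\label{eq:diff}
\tau_U(x)-\tau_U(x')=\lim_{n\to\infty}\left(\frac1{h(F^n(x))}-\frac1{h(F^n(x'))}\right).
\end{equation}
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:trap} to $U''$. For each $t\in S$, the map $\eta\mapsto\sigma(\Psi(t,\eta))$ is $O(r^{-\gamma})$-close to the identity on $U''$, hence $C^1$-close to it on $U'$. For large $r$ it is therefore injective on $U'$, and the image of $U'$ contains $U$. So $(t,\sigma)$ maps
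$$
Q:=\Psi(S\times U')\cap\sigma^{-1}(U)
$$
biholomorphically onto $S\times U$. Since $\|\sigma-\eta_n\|\leq C|t_n|^{-\gamma}$, the set $Q$ is forward invariant, and every orbit in $\sigma^{-1}(U)$ enters it. In the new coordinates $F$ is a skew product
$$
(t,\sigma)\mapsto(f_\sigma(t),\sigma),\qquad f_\sigma(t)=t+1+O(|t|^{-\gamma}).
$$

Let $S':=S(\theta/2,2r)$. This sector is convex, it is invariant under $f_\sigma$ for large $r$, and it eventually contains every orbit. The distance from $t\in S'$ to $\partial S$ is comparable to $|t|$, so Cauchy's estimate gives $f_\sigma'(t)=1+O(|t|^{-1-\gamma})$ on $S'$. Hence $(f^n_\sigma)'$ converges uniformly on $S'\times U$. Fix $t_*\in S'$ and put
$$
\tau_U(t,\sigma):=\lim_{n\to\infty}\big(f_\sigma^n(t)-f_\sigma^n(t_*)\big).
$$
This function is holomorphic, and $\partial_t\tau_U=1+O(|t|^{-\gamma})$. It satisfies \eqref{eq:diff}, and also $\tau_U\circ F=\tau_U+1$, because $f_\sigma^{n+1}(t)-f_\sigma^n(t)\to1$. We extend it to $\sigma^{-1}(U)$ by $\tau_U:=\tau_U\circ F^n-n$.

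For large $r$ we have $\re\partial_t\tau_U>0$, so $\tau_U(\cdot,\sigma)$ is injective on $S'$. As $F$ is injective, so is $(\tau_U,\sigma)$ on $\sigma^{-1}(U)$.

Moreover, $\tau_U(t,\sigma)=t+o(|t|)$. Let $\xi\in\C$, and let $c>0$ be small. By Rouch\'e's theorem on the disc $|t-n|<cn$, the function $\tau_U(\cdot,\sigma)$ takes the value $\xi+n$ for large $n$. Applying $F^{-n}$ shows that $(\tau_U,\sigma)$ is onto $\C\times U$.
\end{proof}

\begin{prop}\label{prop:product}
There is a holomorphic function $\tau$ on $\Omega_R$ such that $\tau\circ F=\tau+1$ and $(\tau,\sigma):\Omega_R\to\C\times R$ is a biholomorphism. In particular, $\Omega_R$ is connected.
\end{prop}

\begin{proof}
Cover $R$ by balls $U_i$ as in Lemma \ref{lem:local}. By \eqref{eq:diff}, we have $\tau_{U_i}-\tau_{U_j}=c_{ij}\circ\sigma$ with $c_{ij}$ holomorphic on $U_i\cap U_j$. Since $R$ is Stein, this cocycle can be written as $c_{ij}=c_i-c_j$ with $c_i$ holomorphic on $U_i$. The functions $\tau_{U_i}-c_i\circ\sigma$ glue to the required $\tau$.
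\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $V$ be the Fatou component containing $\Omega_R$. By the identity principle, $F^n\to0$ locally uniformly on $V$. It remains to prove that $V=\Omega_R$, and we suppose that this fails.

\medskip

{\bf Choice of boundary point:} Since $V$ is connected, it meets $\partial\Omega_R$. Take a point of $\Omega_R$ that is closer to $\partial\Omega_R$ than to $\C^d\setminus V$, and let $B_0\subset\Omega_R$ be the largest ball centered there. Then there is a point $p\in\partial B_0\cap V$ with $p\notin\Omega_R$.

\medskip

{\bf Choice of constants:} We set
$$
\beta:=\frac{3\gamma}{4},\qquad\delta:=\frac{\gamma}{4(2\nu+1)}.
$$

{\bf Notation:} We regard $x_n=F^n(x)$, $h_n:=h(x_n)$ and $t_n:=1/h_n$ as functions of $x$. The letter $B$ denotes a small ball centered at $p$, which we shrink finitely many times. All estimates are uniform on $B$ and hold for large $n$.

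\subsection{The rate of convergence}

\begin{lem}\label{lem:rate}
If $B$ is small enough, then $|x_n|_a\leq n^{-\gamma+\delta}$ on $B$.
\end{lem}

\begin{proof}
The functions $u_n:=\log|x_n|_a/\log n$ are plurisubharmonic on $V$, and on each compact set they are eventually negative. Let $u$ be the upper semicontinuous regularization of $\limsup u_n$. It is plurisubharmonic, and $u=-\gamma$ on $\Omega_R$ by Corollary \ref{cor:open}.

Apply the sub-mean value inequality on balls centered at $p$ whose radius tends to $0$. The proportion of such a ball that lies in $B_0$ tends to $\frac12$. By upper semicontinuity we obtain $u(p)\leq-\frac\gamma2+\frac12u(p)$, and so $u(p)\leq-\gamma$. Hence $u<-\gamma+\delta/2$ near $p$, and Hartogs' lemma gives the uniform bound.
\end{proof}

By the choice of $\delta$, Lemma \ref{lem:rate} and \eqref{eq:h} give
\begin{equation}\label{eq:bounds}
h_n=O(n^{-1+\gamma/8}),\qquad h_{n+1}=h_n-h_n^2+O(n^{-2-\beta}),\qquad|x_n|_a^{\nu+1}\leq n^{-1-\beta}.
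\end{equation}

\subsection{Avoiding the repelling direction}

A priori, $h_n$ could be much smaller than $1/n$ at some points of $B$. We rule this out by showing that $nh_n$ omits two values.

\begin{lem}\label{lem:h}
After shrinking $B$, we have $h_n=\frac1n+O(n^{-1-\beta})$ on $B$.
\end{lem}

\begin{proof}
Suppose that $n\leq j\leq3n$ and $|t_j|\leq3n$ at some point of $B$. By \eqref{eq:bounds} we have $h_{j+1}=h_j\big(1-h_j+O(n^{-1-\beta})\big)$. Since $1-\gamma/8>\beta$, it follows that
\begin{equation}\label{eq:step}
t_{j+1}=t_j+1+O(|h_j|+n^{-\beta})=t_j+1+O(n^{-\beta}).
\end{equation}

Assume now that $nh_n\in\{-1,-\frac12\}$ at some point, so that $t_n\in\{-n,-2n\}$. If $n$ is large, then \eqref{eq:step} and induction give
$$
t_j=t_n+(j-n)+O(n^{1-\beta})\qquad\text{for }n\leq j\leq n+|t_n|.
$$
For $j=n+|t_n|$ we get $t_j=O(n^{1-\beta})$. This contradicts the first estimate in \eqref{eq:bounds}, because $\beta>\gamma/8$.

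Thus, for large $n$, the holomorphic functions $nh_n$ omit $-1$ and $-\frac12$ on $B$. By Montel's theorem they form a normal family. They converge to $1$ on the non-empty open set $B\cap\Omega_R$, hence locally uniformly on $B$. After shrinking $B$, the estimate \eqref{eq:step} therefore applies with $j=n$ for all large $n$. Summing it gives $t_n=n+O(n^{1-\beta})$.
\end{proof}

\subsection{Avoiding the eggbeater}

Next we undo the rotation on all of $B$. We do this in $\C^d$ and not on $M$, because we do not yet know that the points $y_n$ are bounded. Fix a large $n_0$, and for $n\geq n_0$ set
$$
\Lambda_n:=\sum_{j=n_0}^{n-1}k(x_j),\qquad q_n:=e^{\Lambda_n}\cdot x_n,\qquad v_n:=e^{-(\log n)A}q_n.
$$
These are holomorphic functions on $B$.

\begin{lem}\label{lem:v}
The sequence $v_n$ converges uniformly on $B$ to a holomorphic map $v:B\to\C^d\setminus\{0\}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:h} we have $h_n=\log(n+1)-\log n+O(n^{-1-\beta})$. So \eqref{eq:lin} and \eqref{eq:bounds} give
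$$
x_{n+1}=e^{-k(x_n)}\cdot\big(e^{(\log(n+1)-\log n)A}x_n\big)+O_{x_n}(n^{-1-\beta}).
$$
For real $s$, the matrix $e^{sA}$ is diagonal and unitary, and it commutes with the dilations. As $k(x_n)$ is bounded, we deduce that
$$
v_{n+1}=v_n+O_{v_n}(n^{-1-\beta}).
$$
In particular $|v_{n+1}|_a=|v_n|_a\big(1+O(n^{-1-\beta})\big)$. So $|v_n|_a$ stays comparable to $|v_{n_0}|_a$, which is bounded and is non-zero because $h_{n_0}\neq0$. The increments of $v_n$ are then uniformly summable, and the limit does not vanish.
\end{proof}

\begin{lem}\label{lem:cone}
We have $v(B)\subset\ccal$.
\end{lem}

\begin{proof}
Let $g\in\T$. Every forward orbit of the flow $s\mapsto e^{sA}$ is dense in $\T$, and $\log(n+1)-\log n\to0$. Hence $e^{(\log n)A}\to g$ along some subsequence. Along it, $h(q_n)\to h(gv)$ uniformly on $B$. The functions $h(q_n)=e^{\nu\Lambda_n}h_n$ have no zeros, by Lemma \ref{lem:h}. By Hurwitz's theorem, $h(gv)$ either has no zeros on $B$ or vanishes identically.

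At a point of $B\cap\Omega_R$, the vector $q_n$ is a dilate of $y_n$, and the sequence $y_n\in M$ is bounded. There we have
$$
|h(q_n)|=\frac{|q_n|_a^\nu}{|y_n|_a^\nu}=\frac{|v_n|_a^\nu}{|y_n|_a^\nu},
$$
which is bounded away from $0$. So $h(gv)$ has no zeros on $B$.
\end{proof}

\begin{rem}
For the 2-jet \eqref{2jet} we will have $h=z$. A point with $v\notin\ccal$ would then have an orbit whose direction keeps returning to $[0:1]$, as do the orbits described by the Lavaurs-type theorem of \cite{BT}. Lemma \ref{lem:cone} says that the Fatou component of a spiral domain does not reach such orbits. The proof needs no asymptotics for the passage through the eggbeater, and so it needs no assumption on the terms of higher order.
\end{rem}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
Shrink $B$ once more, so that $v(B)$ is relatively compact in $\ccal$. For large $n$, the points $q_n=e^{(\log n)A}v_n$ then lie in a fixed compact subset of $\ccal$. The point $y_n=h_n^{-\gamma}\cdot x_n$ is a dilate of $q_n$ on which $h=1$. Hence $y_n(B)$ lies in a fixed compact subset $L$ of $M\cap\ccal$.

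The set $y_n(B)$ is connected, and for large $n$ it meets $R$, because $B$ meets $\Omega_R$. So it is contained in the compact set $L\cap R$. Together with Lemma \ref{lem:h}, this shows that $p\in\Omega_R$, a contradiction.

Therefore $V=\Omega_R$. The remaining assertions are Corollary \ref{cor:open} and Proposition \ref{prop:product}.
\end{proof}

\section{Applications of the main theorem}

\subsection{Proof of Theorem \ref{th:disc}}

Put $c:=\frac12\sqrt{4b-1}>0$, and let $c^\pm:=-\frac12\pm ic$ be the roots of $u^2+u+b=0$. We use the linear coordinates $\ell_\pm:=w-c^\pm z$, both with weight $1$, and we take
$$
h:=z=\frac{\ell_--\ell_+}{2ic},\qquad A:=\diag(ic,-ic).
$$
Then $\nu=1$ and $k=z-\frac12(\ell_++\ell_-)=\frac z2-w$. The quadratic part $Q=(-z^2,w^2+bz^2)$ of \eqref{2jet} satisfies
$$
\ell_\pm(Q)=w^2-(c^\pm)^2z^2=\ell_\pm\,(w+c^\pm z)=(\pm ic\,h-k)\,\ell_\pm .
$$
So $Q=X$, and every automorphism with 2-jet \eqref{2jet} has the form \eqref{map1}.

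Here $\ccal=\{|\ell_+|\neq|\ell_-|\}$, and hence $M\cap\ccal=\{(1,w):\im w\neq0\}$. Its components are two half-planes. The corresponding basins are disjoint by Definition \ref{def:basin}, and Theorem \ref{th:main} applies to each of them. \qed

\subsection{Proof of Corollary \ref{cor:two}}

By Theorems \ref{th:jet} and \ref{th:main}, it suffices to realize each $R$ as a component of $M\cap\ccal$. The disc was obtained above. For (3) we take $A=0$, so that $M\cap\ccal=M$.

For (2) we take weights $1$ and
$$
h:=(w-z)(w-r^2z),\qquad A:=\diag(0,i).
$$
Then $\ccal=\{|w|\neq|z|,\ |w|\neq r^2|z|\}$. The set $M\cap\{r^2|z|<|w|<|z|\}$ is open and closed in $M\cap\ccal$. Through $u=w/z$, it is the unramified double cover
$$
z^{-2}=(u-1)(u-r^2)
$$
of the annulus $\{r^2<|u|<1\}$. A core curve of this annulus surrounds exactly one of the two roots, so the cover is connected. It is therefore biholomorphic to $\{r<|u|<1\}$.

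We turn to the consequences. If $R$ is hyperbolic, then every entire curve in $\C\times R$ lies in a fibre over $R$, so $\C\times R$ determines $R$. Annuli of different moduli thus give different components.

For $g\geq0$, the curve $z^2+w^{g+1}=1$ is a double cover of $\C$ with $g+1$ branch points. It is connected and has Euler characteristic $1-g$, so it is homotopy equivalent to a wedge of $g$ circles.

Finally, when $R=\D$ the function $\sigma$ is bounded and non-constant. \qed

\subsection{Proof of Corollary \ref{cor:ball}}

Take weights $1$ and $h:=(\pi_1x)^2-\sum_{j\geq2}(\pi_jx)^2$. Choose the diagonal entries of $A$ linearly independent over $\mathbb{Q}$, so that $\T$ is the full diagonal torus. The cone
$$
\Big\{\sum_{j\geq2}|\pi_jx|^2<|\pi_1x|^2\Big\}
$$
is contained in $\ccal$, and its boundary is disjoint from $\ccal$. Its intersection with $M$ is an unramified double cover of the unit ball of $\C^{d-1}$, through $x\mapsto(\pi_jx/\pi_1x)_{j\geq2}$. Each of the two sheets is a component of $M\cap\ccal$ biholomorphic to the ball, and Theorems \ref{th:jet} and \ref{th:main} apply. \qed

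\begin{rem}
All our components have a factor $\C$, and in dimension two they have finitely generated fundamental group. We do not know whether an invariant attracting Fatou component of an automorphism of $\C^2$ can be Kobayashi hyperbolic, or whether it can have infinite topological type.
\end{rem}

\section{Polynomial examples}

We now prove Theorem \ref{th:poly}. Let $d=2$, and choose $h$ and $A$ so that $R$ is a component of $M\cap\ccal$. Put $f:=\mathrm{Id}+X$ and $J:=\det df$. Conjugating $df$ by a dilation shows that $J=1+O(|x|_a^\nu)$.

The germ $(x,s)\mapsto(f(x),s/J(x))$ of $(\C^2\times\C,0)$ has Jacobian $1$. Apply Theorem \ref{th:jet} to it with $N:=\max_ja_j+2\nu+1$, and compose with $(x,s)\mapsto(x,s/2)$. We obtain a polynomial automorphism
\begin{equation}\label{eq:G}
G(x,s)=\Big(f(x),\ \frac{s}{2J(x)}\Big)+O(\rho^N),\qquad\rho:=\max(|x|_a,|s|).
\end{equation}
Where $s=O(|x|_a)$, the first component of $G$ satisfies \eqref{map1}, so Lemma \ref{lem:exp} applies to it.

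Write $(x_n,s_n):=G^n(x,s)$. Let $\Omega$ be the set of points such that $s_n\to0$ and $(x_n)$ has the two properties of Definition \ref{def:basin}.

\begin{lem}\label{lem:polyfib}
The set $\Omega$ is open, $G^n\to0$ locally uniformly on $\Omega$, and $\Omega$ is biholomorphic to $\C^2\times R$.
\end{lem}

\begin{proof}
\emph{Step 1: the map $\sigma$.} We use coordinates $(t,\eta,\zeta)$ with $x=\Psi(t,\eta)$, $s=\zeta/t$ and $|\zeta|<1$. Then $s=O(|x|_a)$, and since $\gamma N\geq2$, formula \eqref{eq:G} gives $\zeta_1=\zeta/2+O(1/|t|)$. So Proposition \ref{prop:trap} holds with the same proof, uniformly in $\zeta$, and $\zeta_n\to0$.

Conversely, an orbit in $\Omega$ satisfies $|s_{n+1}|\leq\frac23|s_n|+O(n^{-2})$ for large $n$. Hence $s_n=O(n^{-2})$, and the orbit enters one of these charts. Thus $\Omega$ is open, $G^n\to0$ locally uniformly on it, and $\sigma:=\lim\eta_n:\Omega\to R$ is holomorphic and $G$-invariant.

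\emph{Step 2: the map $\tau$.} Let $U$, $S$, $S'$ be as in Lemma \ref{lem:local}. As in that proof, we may replace $\eta$ by $\sigma$ as a coordinate. On $S\times U\times\D$ the map $G$ becomes
$$
(t,\sigma,\zeta)\mapsto\Big(t+1+O(|t|^{-\gamma}),\ \sigma,\ \frac\zeta2+O(|t|^{-1})\Big).
$$
The set $S'\times U\times\frac12\D$ is forward invariant, and every orbit in $\sigma^{-1}(U)$ enters it. On this set we differentiate with respect to $(t,\zeta)$, keeping $\sigma$ fixed. For large $r$, Cauchy's estimates give
\begin{align*}
\|dt_{n+1}-dt_n\|&\leq C\big(|t_n|^{-1-\gamma}\|dt_n\|+|t_n|^{-\gamma}\|d\zeta_n\|\big),\\
\|d\zeta_{n+1}\|&\leq\tfrac23\|d\zeta_n\|+C|t_n|^{-2}\|dt_n\|.
\end{align*}
As long as $\|dt_j\|\leq2$ for $j<n$, the second inequality yields $\|d\zeta_n\|\leq(2/3)^n+O(|t_n|^{-2})$. The first then bounds the total variation of $dt_n$ by $O(|t|^{-\gamma})$. By induction this holds for all $n$, and $dt_n$ converges uniformly. Therefore
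$$
\tau_U:=\lim_{n\to\infty}\big(t_n(t,\sigma,\zeta)-t_n(t_*,\sigma,0)\big)
$$
is holomorphic, and it satisfies $d\tau_U=dt+O(|t|^{-\gamma})$ and $\tau_U\circ G=\tau_U+1$. We extend it to $\sigma^{-1}(U)$ by the last relation.

The analogue of \eqref{eq:diff} holds. As in Proposition \ref{prop:product}, we can thus correct the functions $\tau_U$ by functions of $\sigma$ and glue them to a holomorphic function $\tau$ on $\Omega$.

\emph{Step 3: the fibres of $(\tau,\sigma)$.} Let $W\subset\C$ be a disc, and let $Z_n$ be the part of $S'\times U\times\frac12\D$ where $\tau_U\in W+n$. The function $\tau_U$ is injective in $t$, and $\tau_U=t+o(|t|)$ uniformly. By Rouch\'e's theorem, $(\tau_U-n,\sigma,\zeta)$ identifies $Z_n$ with $W\times U\times\frac12\D$ for large $n$. The map $G:Z_n\to Z_{n+1}$ preserves the first two coordinates and acts on the third by
$$
g_n(\zeta)=\frac\zeta2+O\Big(\frac1n\Big).
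$$
On $\frac14\D$ we then have $g_n'=\frac12+O(1/n)$ and $g_n''=O(1/n)$.

Put $\Gamma_{n,m}:=g_{n+m-1}\circ\dots\circ g_n$. Two orbits starting in $\frac14\D$ approach each other at the rate $(2/3)^m$, so the Koenigs limits
$$
\psi_n:=\lim_{m\to\infty}\frac{\Gamma_{n,m}-\Gamma_{n,m}(0)}{\Gamma_{n,m}'(0)}
$$
exist on $\frac14\D$. They depend holomorphically on the point of $W\times U$, and $\psi_n'=1+O(1/n)$. For large $n$, the map $\psi_n$ is therefore injective and its image contains $\frac18\D$.

By construction, $\psi_{n+1}\circ g_n=\alpha_n\circ\psi_n$, where $\alpha_n$ is affine, with slope $\frac12+O(1/n)$ and $\alpha_n(0)=O(1/n)$. Fix a large $n_1$. On the set where $(\tau_U,\sigma)\in W\times U$, define
$$
\psi:=\alpha_{n_1}^{-1}\circ\dots\circ\alpha_{n-1}^{-1}\circ\psi_n\circ\zeta_n .
$$
At each point this is defined and independent of $n$ for large $n$. It is injective on each fibre of $(\tau_U,\sigma)$, because $G$ and $\psi_n$ are injective. It maps each fibre onto $\C$, because $G$ is surjective and every point of $\C$ is sent into $\frac18\D$ by $\alpha_{n-1}\circ\dots\circ\alpha_{n_1}$ for large $n$.

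Thus $(\tau,\sigma):\Omega\to\C\times R$ is a holomorphic fibre bundle with fibre $\C$, and its transition maps are necessarily affine. The base is Stein, and $H^2(\C\times R,\Z)=0$ because $R$ is an open Riemann surface. So the associated line bundle is trivial, and the vanishing of $H^1(\C\times R,\mathcal O)$ shows that the affine bundle is trivial too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poly}]
Clearly $G(\Omega)=\Omega$ and $0\in\partial\Omega$. Suppose that the Fatou component containing $\Omega$ is strictly larger, and choose $p$ and $B$ as in Section \ref{sec:proof}.

Let $\rho_n$ be the value of $\rho$ at $(x_n,s_n)$. The function $\log\rho$ is plurisubharmonic, and $\rho_n\asymp n^{-\gamma}$ on $\Omega$. So the proof of Lemma \ref{lem:rate} gives $\rho_n\leq n^{-\gamma+\delta}$ on $B$. Since $N\geq2\nu+1$, the error in \eqref{eq:G} is $O(n^{-2-\beta})$ along these orbits. Hence \eqref{eq:bounds} and Lemma \ref{lem:h} remain valid, and $s_n=O(n^{-2-\beta})$.

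By Lemma \ref{lem:h}, $|x_n|_a$ is bounded below by a multiple of $n^{-\gamma}$, so $|s_n|\leq|x_n|_a$ for large $n$. Therefore \eqref{eq:lin} holds along the orbits of $B$. Lemmas \ref{lem:v} and \ref{lem:cone} and the end of the proof of Theorem \ref{th:main} now apply without change. They give $p\in\Omega$, a contradiction.

So $\Omega$ is a Fatou component, and by Lemma \ref{lem:polyfib} it is biholomorphic to $\C^2\times R$.
\end{proof}

\end{document}
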